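# The poles of degenerate Eisenstein series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a uniform bound for the order of every pole in $\mathrm{Re}\,s\ge0$ of a degenerate Eisenstein series on a split group. The number field, maximal parabolic, character and section are arbitrary. The bound is attained for all classical groups and $G_2$, and for the other groups unless a Hecke $L$-function vanishes at a specified point of $(0,1)$. We deduce two conjectures of Choie and Getz, and we also treat Eisenstein series induced from arbitrary discrete representations.

## 1. Results

Let $F$ be a number field with adèle ring $\mathbb A$. Induction is normalized, sections are holomorphic and $K$-finite, and Hecke $L$-functions are completed. Hecke characters and discrete automorphic representations are unitary and trivial on the usual central subgroup $\mathbb R_{>0}^n$. Write $S_\ell$ for the irreducible $\ell$-dimensional representation of $\mathrm{SL}_2$. The multiplicity $[V:S_\ell]$ is zero unless $\ell$ is a positive integer.

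Let $G$ be split, simple and simply connected. Let $P=MN$ be a maximal parabolic with fundamental weight $\omega$, and let $\chi$ be a Hecke character. Let $E(f,s)$ be the Eisenstein series of a section $f$ of
$$I(s)=\mathrm{Ind}_P^G\big((\chi|\cdot|^s)\circ\omega\big).$$
The weight $\omega$ grades the dual nilradical as $\hat{\mathfrak n}=\bigoplus_{j=1}^6\hat{\mathfrak n}_j$, and the principal $\mathrm{SL}_2$ of $\hat M$ acts on each piece. Put
$$d=d(\chi,s_0)=\sum_{j:\ \chi^j=1}[\hat{\mathfrak n}_j:S_{2js_0-1}].$$

**Theorem 1.** *Let $\mathrm{Re}\,s_0\ge0$.*

*(a) For every section $f$, the pole of $E(f,s)$ at $s_0$ has order at most $d$.*

*(b) If $d>0$, some section attains order $d$, provided the following holds.*

> **(NV)** *$L(\varrho,\chi^j)\ne0$ whenever $\varrho\in(0,1)$ is congruent modulo $\mathbb Z$ to $js_0-\frac{\ell-1}2$ for a summand $S_\ell\subset\hat{\mathfrak n}_j$.*

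*(c) In types $A,B,C,D,G_2$, condition (NV) holds whenever $d>0$. Thus the maximal order is always exactly $d$ in these types.*

For example, for the abelian radical in $E_7$ one has $\hat{\mathfrak n}=S_{17}\oplus S_9\oplus S_1$. This gives the simple poles $9,5,1$ of [HS].

**Theorem 2.** *Let $G$ be any connected reductive group over $F$. An Eisenstein series induced from a discrete automorphic representation of a maximal Levi subgroup has only real poles in $\mathrm{Re}\,s\ge0$, and hence only finitely many.*

The next theorem depends on Arthur's classification [A], and inherits any hypotheses on which that rests. The first two do not use it.

**Theorem 3.** *Let $G=\mathrm{Sp}_{2n}$ or split $\mathrm{SO}_{2n+1}$. Induce $\mathrm{Speh}(\tau,a)|\det|^s\otimes\sigma$, where $\tau$ is cuspidal and $\sigma$ is any discrete representation, with Arthur parameter $\boxplus_i\,\tau_i\boxtimes S_{b_i}$. The pole of the Eisenstein series at $s_0>0$ has order at most*
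$$\sum_{i:\ \tau_i\simeq\tau}[S_a\otimes S_{b_i}:S_{2s_0-1}]+[Q:S_{4s_0-1}].$$
*Here $Q=\wedge^2S_a$ if $\tau$ is self-dual of the same type as $\hat G$, $Q=\mathrm{Sym}^2S_a$ if it is self-dual of the opposite type, and $Q=0$ otherwise.*

### Previous results

Hegde [He] found the formula $d(1,s_0)$ and proved it for $\chi=1$ and the everywhere spherical section. Other sections had been treated family by family:

- Siegel series by Kudla–Rallis [KR] and Ikeda [I];
- Jordan algebra radicals by Hanzer–Savin [HS];
- $\mathrm{GL}_n$ in [MW2, HM, GS], symplectic groups in [Ha], and $\mathrm{Spin}_8$ in [Se];
- $E_6,E_7,E_8$ by Halawi–Segal [HaS], using a computer and leaving aside general archimedean sections.

Theorem 2 is classical for cuspidal data [MW, IV]. The case of Theorem 3 with $\sigma$ generic and cuspidal is in [JLZ]. We do not claim that the bound in Theorem 3 is always attained, and we do not determine the exact order in Theorem 1 when (NV) fails.

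**Corollary.** *Conjectures 1.3 and 1.4 of Choie–Getz [CG] hold. That is, the Eisenstein series attached to $K$-finite Schwartz functions on a Braverman–Kazhdan space have all their poles in one finite set, and have none unless $\chi^{60}=1$.*

*Proof.* By [CG, GHL], the sections in question are holomorphic sections multiplied by $\prod_j\prod_{S_\ell\subset\hat{\mathfrak n}_j}L(js+\frac{\ell+1}2,\chi^j)$. The functional equation exchanges them with sections of the same kind for the opposite parabolic and the opposite half-plane. By Theorem 1(a), a pole lies at $0$ or at some $\pm\frac{\ell+1}{2j}$, and requires $\chi^j=1$ for some $j\le6$. ∎

### Method

Polar terms grow more slowly than the series itself. Franke's theorem therefore expresses them through Eisenstein series at points closer to the unitary axis. Unitarity at one unramified place then yields a Hecke operator that kills them. This settles the integral points. We reduce the other points to these by showing that an Iwahori-fixed vector at a single prime can imitate any local section, and also any real zero of an $L$-function.

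Several ingredients have antecedents. Removing a pole by a condition at one $p$-adic place is an idea from [HS], and the use of unitarity goes back to Kim [K]. For earlier uses of Franke's filtration to prove holomorphy, see the introduction of [GG]. The pairing of zeros in §6 and the equivariant class in §8 are inspired by Kazhdan–Okounkov [KO].

## 2. Growth of polar terms

In this section $G$ is any connected reductive group. Let $\mathfrak a$ be the real span of the relative roots, with a Weyl-invariant inner product. For $\lambda\in\mathfrak a_{\mathbb C}$ put
$$g(\lambda)=\max\{\langle\mathrm{Re}\,\lambda,H\rangle: H\text{ dominant},\ |H|\le1\}.$$
This is the norm of the projection $(\mathrm{Re}\,\lambda)_+$ of $\mathrm{Re}\,\lambda$ to the dominant cone. The *growth* of an automorphic form is the maximum of $g$ over its cuspidal exponents.

For a standard Levi $L$, let $W^L$ be the set of $w\in W$ keeping the positive roots of $L$ positive. Let $\nu$ be a nonpositive combination of those roots, and let $\mu$ be orthogonal to them. For $w\in W^L$, the vector $w\nu$ pairs nonpositively with dominant vectors, so
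$$g(w(\nu+\mu))\le g(w\mu)\le|\mathrm{Re}\,\mu|. \tag{2.1}$$
The last inequality is strict unless $w\,\mathrm{Re}\,\mu$ is dominant. The cuspidal exponents of a discrete representation of $L$ are real and are such combinations $\nu$ [MW, I.4.11, V.3].

By a *Laurent coefficient* at $\mu'$ of a meromorphic family we mean a Taylor coefficient at $\mu'$ after clearing a polynomial denominator. Franke [F, Theorem 14] filters automorphic forms by any function of $(\mathrm{Re}\,\lambda)_+$ that is strictly monotone for the dominance order, and spans the graded pieces by Laurent coefficients. The norm is such a function. This gives:

> **(F)** An automorphic form of growth $<R$ is a finite sum of Laurent coefficients, at points $\mu'$ with $|\mathrm{Re}\,\mu'|<R$, of Eisenstein series induced from irreducible discrete representations $\pi'$ of standard Levis $L$. The case $L=G$ is allowed.

Let $P=MN$ be maximal, and let $\varpi\ne0$ be dominant and orthogonal to the roots of $M$. Let $E(f,s)$ be induced from a discrete representation of $M$ twisted by $s\varpi$. It is holomorphic on $\mathrm{Re}\,s=0$ [MW, VI.2]. Its *polar coefficients* at $s_0$ are the coefficients of the negative powers of $s-s_0$.

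**Lemma 2.1.** *If $\mathrm{Re}\,s_0>0$, the polar coefficients at $s_0$ have growth less than $R=|\varpi|\,\mathrm{Re}\,s_0$.*

*Proof.* Each cuspidal component of $E(f,s)$ is a sum of terms indexed by elements $w\in W^M$, with exponents $w(\nu+s\varpi)$, where $\nu$ is a cuspidal exponent of the inducing representation [BL, §6]. The term $w=1$ is a cuspidal component of $f$ itself, so it is holomorphic. The exponents of a polar coefficient are therefore among the $w(\nu+s_0\varpi)$ with $w\neq1$. For these $w$ the vector $w\varpi$ is not dominant. Apply (2.1). ∎

**Proof of Theorem 2.** Take a cuspidal exponent of a nonzero polar coefficient. By Lemma 2.1 and (F), it can be written in two ways:
$$w(\nu+s_0\varpi)=w'(\nu'+\mu'),\qquad |\mathrm{Re}\,\mu'|<R.$$
Put $\xi=w'^{-1}w\varpi$. Since $\nu$ and $\nu'$ are real, $\mathrm{Im}\,\mu'=(\mathrm{Im}\,s_0)\xi$. If $\mathrm{Im}\,s_0\ne0$, then $\xi$ is orthogonal to the roots of $L$, hence to $\nu'$. It follows that $\langle\mathrm{Re}\,\mu',\xi\rangle=R|\xi|$, which contradicts $|\mathrm{Re}\,\mu'|<R$. So the poles are real. They are finite in number because the series converges for large $\mathrm{Re}\,s$. ∎

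## 3. The constant term

Sections 3–7 prove Theorem 1. By Theorem 2 we may fix a real $s_0>0$. Put $t=s-s_0$.

Let $T\subset B\subset P$ be a split maximal torus and a Borel subgroup. Replace $G$ by $(G\times T)/Z(G)$, which has connected centre, and extend $\omega$. The maximal pole order is unchanged: sections and Eisenstein series restrict to the derived group, and modulo the centre every adelic point is a point of that group times an element of $K_\infty G(\mathbb A_{\rm fin})$.

Let $\Phi$ be the set of **coroots**. Put $j(\alpha)=\alpha(\omega)$ and $\mathrm{Inv}(w)=\{\alpha>0:w\alpha<0\}$. Let $\varpi$ be the projection of $\omega$ to $\mathfrak a$, and set
$$\theta_\lambda=(\chi\circ\omega)|\cdot|^\lambda,\qquad \lambda_s=s\varpi-\rho_M,\qquad\lambda^0=\lambda_{s_0}.$$
After a central twist, $I(s)\subset\mathrm{Ind}_B^G\theta_{\lambda_s}$. Define
$$\Psi=\{\alpha:\chi^{j(\alpha)}=1,\ \alpha(\lambda^0)\in\mathbb Z\},\qquad\Phi_0=\{\alpha\in\Psi:\alpha(\lambda^0)=0\}.$$
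Let $W_0$ be the Weyl group of $\Phi_0$. By Steinberg's connectedness theorem it is the stabilizer of $\theta_{\lambda^0}$. Since $g(\lambda^0)=s_0|\varpi|$, (2.1) gives $W_0\cap W^M=\{1\}$.

Let $n_i$ be the number of positive $\alpha\in\Psi$ with $\alpha(\lambda^0)=i$. Positive coroots of $M$ take values $\le-1$. A summand $S_\ell\subset\hat{\mathfrak n}_j$ contributes the string of values $js_0-\frac{\ell-1}2,\dots,js_0+\frac{\ell-1}2$. Its centre is positive, so it contains $1$ whenever it contains $0$. Hence
$$d=n_1-n_0. \tag{3.1}$$

Let $\mathcal O$ be the ring of holomorphic germs at $s_0$, and $\mathcal K$ its fraction field. Vectors in $\mathcal K^{W^M}$ are multiplied coordinatewise, with unit $\mathbf 1$. Let $\mathcal R$ be the ring of vectors $r$ such that on each set $yW_0\cap W^M$ one has $r_w=r^y(w\lambda_s)$, for some germ $r^y$ holomorphic at $y\lambda^0$. It contains $\mathcal O$, because $s$ is locally a holomorphic function of $\langle\lambda_s,\lambda_s\rangle$.

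Given functions $\phi_\alpha$ of one variable, write $[\phi]$ for the vector with coordinates $\prod_{\alpha\in\mathrm{Inv}(w)}\phi_\alpha(\alpha(\lambda_s))$.

**Lemma 3.1.** *For $\alpha\in\Phi$, let $\phi_\alpha$ be holomorphic and nonzero at $\alpha(\lambda^0)$, and depend only on the orbit $W_0\alpha$. Suppose that $\phi_\alpha(z)\phi_{-\alpha}(-z)=1$, and that $\phi_\alpha(0)=1$ if $-\alpha\in W_0\alpha$. Then $[\phi]\in\mathcal R^\times$.*

*Proof.* Write $\phi_\alpha(z)=k_\alpha(z)/k_{-\alpha}(-z)$ as follows. On a self-opposite orbit take $k=\sqrt\phi$ with $k(0)=1$. On a pair of opposite orbits take $k=\phi$ on one and $k=1$ on the other. Then
$$[\phi]_w=\prod_{\beta>0}k_\beta(\beta(\lambda_s))\Big/\prod_{\beta>0}k_{w^{-1}\beta}(\beta(w\lambda_s)),$$
and $k_{w^{-1}\beta}$ depends only on $wW_0$. ∎

Use the standard additive character, self-dual measures, and Weyl representatives in $G(\mathbb Z)$. The intertwining operators on $\mathrm{Ind}_B^G\theta_\lambda$ factor as
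$$M(w,\lambda)=\prod_{\alpha\in\mathrm{Inv}(w)}c_\alpha(\alpha(\lambda))\ \bigotimes_uN_u(w,\lambda),\qquad c_\alpha(z)=\frac{L(1-z,\chi^{-j(\alpha)})}{L(1+z,\chi^{j(\alpha)})}.$$
We use the following standard facts about the normalized operators $N_u$ (see [KS]).

- They satisfy the cocycle relation up to constant signs, whose product over $u$ is $1$. With unramified data they fix the spherical vector.
- A rank one operator with inducing character $\eta|\cdot|^z$, $\eta$ unitary, is holomorphic for $\mathrm{Re}\,z>-1$. It is the identity if $\eta=1$ and $z=0$.
- At a finite place, its only real pole is a simple pole at $z=-1$, present when $\eta=1$.

Put $\Phi_u=\{\alpha:\chi_u^{j(\alpha)}=1\}$, with Weyl group $W_u$. For $\alpha\in\Phi_u$, conjugating $s_\alpha$ to a simple reflection shows that $N_u(ws_\alpha)=\pm N_u(w)$ on the hyperplane $\alpha(\lambda)=0$. Define $\ell_{u,w}(f)=\pm N_u(w,\lambda)f(1)$, choosing the signs so that at $\lambda=0$ this functional depends only on $wW_u$. For unramified $\chi_u$ take all signs $+$. Then
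$$\ell_{u,ws_\alpha}=\ell_{u,w}\quad\text{on }\alpha(\lambda)=0,\qquad\alpha\in\Phi_u. \tag{3.2}$$
The product over $u$ of the chosen signs is constant on each coset $wW_0$.

For a local section $f_u$ of $I_u(s)$, put $a(f_u)=(\ell_{u,w}(f_u))_{w\in W^M}$. These vectors form an $\mathcal O$-module $\Lambda_u\subset\mathcal K^{W^M}$.

We now isolate the zeros and poles of $c_\alpha$. Let $\gamma_\alpha(z)=\frac{z+1}{z-1}$ for $\alpha\in\Psi$, and $\gamma_\alpha=1$ otherwise. If $\alpha(\lambda^0)$ has fractional part $\varrho_\alpha\ne0$, put
$$\zeta_\alpha(z)=\Big(\frac{z-\varrho_\alpha}{z+1-\varrho_\alpha}\Big)^{o_\alpha},\qquad o_\alpha=\mathrm{ord}_{z=\varrho_\alpha}L(z,\chi^{j(\alpha)}).$$
Otherwise put $\zeta_\alpha=1$. Write simply $\gamma,\zeta$ for $[\gamma],[\zeta]$.

Lemma 3.1 applies to $c_\alpha/(\gamma_\alpha\zeta_\alpha)$. For its last hypothesis, note that $c_\alpha(0)$ is $-1$ for the trivial character and $1$ for a quadratic one. The constant term along $B$ is $E_B=\sum_{w\in W^M}M(w,\lambda_s)f$. Hence, for a fixed $r\in\mathcal R^\times$ and all $f=\otimes f_u$,
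$$E_B(f,s)(1)=\sum_{w\in W^M}r_w\gamma_w\zeta_w\prod_ua(f_u)_w. \tag{3.3}$$
Evaluating at $\mathbf t\in T(\mathbb A)$ instead inserts the vector $(\delta_B^{1/2}\cdot w\theta_{\lambda_s})(\mathbf t)$, which lies in $\mathcal R$. The other cuspidal components of $E$ vanish, so $E$ and $E_B$ have the same pole order.

## 4. Finite places

Call a finite place $v$ *good* if $F_v/\mathbb Q_p$ and $\chi_v$ are unramified. Let $q$ be its residue cardinality and $\mathcal H$ its Iwahori–Hecke algebra. The finite Hecke algebra $\mathcal H_0$ is generated by the parahoric idempotents $e_\beta$, for $\beta$ simple, and contains the spherical idempotent $e_K$. The Bernstein subalgebra consists of elements $\Theta_p$, where $p$ is a regular function on the unramified characters of $T(F_v)$.

Let $x_\alpha$ be the value of $\theta_{\lambda,v}\circ\alpha$ at a uniformizer. Put
$$A(x)=\frac{1-qx}{(1+q)(1-x)},\qquad\text{so that}\quad A(x)+A(x^{-1})=1.$$
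For Iwahori-fixed $f$, and with $\alpha=w^{-1}\beta$,
$$\ell_w(\Theta_pf)=p(w\theta_{\lambda,v})\,\ell_w(f),\qquad \ell_w(e_\beta f)=A(x_\alpha)\ell_w(f)+A(x_\alpha^{-1})\ell_{s_\beta w}(f). \tag{4.1}$$
The second formula follows from the rank one identities
$$(1+q)(e_\beta f)(1)=f(1)+qf(s_\beta),\qquad M(s_\beta)f(1)=f(s_\beta)+\frac{(1-q^{-1})x_\beta}{1-x_\beta}f(1).$$

At a regular character, the functionals $M(w)f(1)$ for $w\in W$ are coordinates on the Iwahori-fixed vectors [C]. For generic $s$ the character $\theta_{\lambda_s,v}$ is regular. The coordinates with $w\notin W^M$ then vanish on $I_v(s)$, and by a dimension count they cut it out.

Thus $f\mapsto a(f)$ identifies meromorphic Iwahori-fixed sections of $I_v(s)$ with $\mathcal K^{W^M}$. The action is given by (4.1), except that $(e_\beta a)_w=a_w$ when $s_\beta w\notin W^M$. The values $(hf)(1)$ for $h\in\mathcal H_0$ determine $f|_{K_v}$, so the holomorphic sections form the lattice
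$$\Lambda_v^{\rm Iw}=\{a:(ha)_1\in\mathcal O\text{ for all }h\in\mathcal H_0\}. \tag{4.2}$$

**Lemma 4.1.** *Let $u$ be any finite place. Let $v$ be a good place, possibly for another field and character, with $\Phi_v=\Phi_u$. Then $\Lambda_u=\Lambda_v^{\rm Iw}$. In particular $\mathbf 1\in\Lambda_u$.*

*Proof.* Consider tuples $(a_w)_{w\in W}$ of meromorphic germs at $\lambda^0\in\mathfrak a_{\mathbb C}$ such that:

1. $a_w\prod_{\alpha\in\mathrm{Inv}(w)\cap\Phi_u}(\alpha(\lambda)+1)$ is holomorphic;
2. $a_w=a_{ws_\alpha}$ on $\alpha(\lambda)=0$, for $\alpha\in\Phi_u$.

The operators $e_\beta$ of (4.1) preserve these conditions. Indeed, for $\alpha=w^{-1}\beta>0$,
$$(e_\beta a)_w=(e_\beta a)_{s_\beta w}=a_w+A(x_\alpha^{-1})(a_{ws_\alpha}-a_w).$$
If $\alpha\in\Phi_u$, the pole along $\alpha(\lambda)=0$ cancels by (2), and the pole along $\alpha(\lambda)=-1$ cancels against the zero of $A(x_\alpha^{-1})$. This gives (1). Condition (2) persists because $x_{s_{\alpha'}\alpha}=x_\alpha$ on the hyperplane of any $\alpha'\in\Phi_u$.

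Let $f$ be a standard section of $I_u(s)$. Extend it to a standard section of the full principal series. The tuple $(\ell_{u,w}f)$ satisfies (1) and (2). Let $f'$ be the meromorphic Iwahori-fixed section at $v$ with the same tuple. Every $(hf')(1)$ is holomorphic by (1), so $f'$ is holomorphic.

At a generic point of the line $\lambda_s$, the normalizing factors at $u$ and $v$ have a holomorphic nonzero ratio. So $M(w)f'(1)=0$ on that line for $w\notin W^M$, as is the case for $f$. Hence $f'$ restricts to a section of $I_v(s)$, and $\Lambda_u\subset\Lambda_v^{\rm Iw}$.

For equality, choose for each $w\in W^M$ a standard section at $u$ that is nonzero at $w^{-1}$ and supported very near $Pw^{-1}$. The matrix of the functionals $M(w')f(1)$ on these sections is triangular for the Bruhat order, with units on the diagonal. The same holds at $v$ for the basis supported on Iwahori orbits. The normalizing factors at $u$ and $v$ have equal orders at $s_0$, since $\Phi_u=\Phi_v$. The two determinants therefore have the same order, and the inclusion is an equality. ∎

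Put $A_w=\prod_{\beta>0}A(x_{w^{-1}\beta})$, evaluated at $\lambda_s$. It vanishes for $w\notin W^M$. Define
$$(a,b)=\sum_{w\in W^M}A_wa_wb_w.$$
Since $A_{s_\beta w}/A_w=A(x_\alpha^{-1})/A(x_\alpha)$, each $e_\beta$ is self-adjoint. So each $h\in\mathcal H_0$ has an adjoint $h^*\in\mathcal H_0$, and $e_K^*=e_K$. By Macdonald's identity, $C=(\mathbf 1,\mathbf 1)$ is a nonzero constant. Consequently
$$e_Ka=C^{-1}(\mathbf 1,a)\,\mathbf 1. \tag{4.3}$$

Call a good place *adapted* if $\Phi_v=\Psi$. By Lemma 4.1, all adapted places have the same lattice, which we denote by $\Lambda$.

**Lemma 4.2.** *At an adapted place:*

*(i) Every $\mathcal H$-stable $\mathcal O$-submodule of $\Lambda$ is $\mathcal R$-stable. In particular $\mathcal R\subset\Lambda$.*

*(ii) $(A_w/A_1)_w\in\gamma\mathcal R^\times$ and $A_1\in t^d\mathcal O^\times$.*

*(iii) $t^d\sum_w\gamma_wa_w\in\mathcal O$ for all $a\in\Lambda$.*

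*Proof.* The stabilizer of $\theta_{\lambda^0,v}$ is $W_0$. So by (4.1) the $\Theta_p$ approximate any element of $\mathcal R$ to any order in $t$. Submodules of $\Lambda$ are $t$-adically closed, which gives (i).

Next, $A(x^{-1})/A(x)=(q-x)/(1-qx)$. This equals $-1$ at $x=1$ and $1$ at $x=-1$, so Lemma 3.1 applies to its quotient by $\gamma_\alpha$. The order of $A_1$ is $n_1-n_0=d$. This gives (ii).

By (4.3), $(\mathbf 1,a)\in\mathcal O$ for all $a\in\Lambda$. Together with (i) and (ii), this gives (iii). ∎

## 5. Integral points

**Lemma 5.1.** *Let $L$ be a split $p$-adic group with connected centre. Let $\pi$ be an irreducible unitary spherical representation with Satake character $\theta$. Suppose that whenever $\theta\circ\alpha=|\cdot|^z$ with $z$ real, $z$ is an integer. Exclude the case where the nilpotent orbit in the proof is $4A_1\subset E_8$. Then the real parts of all Jacquet exponents of $\pi$ are nonpositive combinations of simple roots.*

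*Proof.* By Barbasch–Moy [BM], we may pass to the graded Hecke algebra of the centralizer of the compact part of $\theta$. Its real parameter $\nu$ is integral.

Write $\nu=h/2+\nu_1$. Here $h$ comes from an $\mathfrak{sl}_2$-triple through a generic element of the $1$-eigenspace of $\mathrm{ad}\,\nu$, and $\nu_1$ lies in the centralizer $\mathfrak z$ of the triple. If $\nu_1=0$, then $\pi$ is the Aubert dual of a tempered representation, and Casselman's criterion gives the conclusion.

We use the classification of the spherical unitary dual ([B]; [BC], main theorem). It says that, except for the orbit $4A_1\subset E_8$, unitarity of $\pi$ forces the principal series of the graded Hecke algebra of $\mathfrak z$ at $\nu_1$ to be irreducible and unitary.

The roots of $\mathfrak z$ take integer values on $\nu_1$, because $h$ centralizes $\mathfrak z$. By irreducibility none of these values is $\pm1$. So the principal series stays irreducible and Hermitian at $x\nu_1$ for all $x\ge1$, and hence stays unitary. Real unitary parameters are bounded, so $\nu_1=0$. ∎

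Call $(\chi,s_0)$ *integral* if $\Psi=\{\alpha:\chi^{j(\alpha)}=1\}$. In that case infinitely many places are adapted. For $\chi$ of finite order this is Chebotarev's theorem. For $\chi$ of infinite order, infinitely many $v$ have $\chi_v^{60}\ne1$.

Let $\delta$ be the coordinate vector at $w=1$. It lies in $\mathcal R\subset\Lambda$, because $W_0\cap W^M=\{1\}$. Put $\Delta=\mathcal O\mathcal H\delta$.

**Proposition 5.2.** *Let $(\chi,s_0)$ be integral and let $v$ be adapted. For every $b\in\Delta$ and every section $f^v$ away from $v$, the series $E(b\otimes f^v,s)$ is holomorphic at $s_0$.*

*Proof.* Put $\theta=\theta_{\lambda^0,v}$ and $R=s_0|\varpi|$. By Lemma 2.1 and (F), each polar coefficient of $E(\mathbf 1\otimes f^v,s)$ is a sum of Laurent coefficients attached to data $(L,\pi',\mu')$ with $|\mathrm{Re}\,\mu'|<R$.

Average over $K_v$ and project to the generalized eigenspace of the spherical Hecke algebra. We may then assume that each $\pi'_v$ is spherical, and that $\mathrm{Ind}(\pi'_v,\mu')$ has Satake character conjugate to $\theta$.

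Each $\pi'_v$ is unitary, and it satisfies the integrality hypothesis of Lemma 5.1 because $\Phi_v=\Psi$. The excluded case cannot occur. It would require $L=G$ of type $E_8$ with real parameter $\lambda^0$. The closure of the orbit would then contain the principal nilpotent of the rank seven Levi $\hat M$, hence the orbit $A_2$, which is not in the closure of $4A_1$.

By Lemma 5.1, the geometric lemma and (2.1), every Jacquet exponent of $\mathrm{Ind}(\pi'_v,\mu')$ has $g<R$. But $g(\lambda^0)=R$. So these exponents are conjugates of $\theta$ different from $\theta$.

Choose $p$ equal to $1$ to high order at $\theta$, and vanishing to high order at its other conjugates. On the Iwahori-fixed vectors of $\mathrm{Ind}(\pi'_v,\mu)$, the operator $\Theta_p$ then vanishes to high order at $\mu=\mu'$. It therefore kills all the polar coefficients, and $E(\Theta_p\mathbf 1\otimes f^v,s)$ is holomorphic.

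By (4.1), $\Theta_p\mathbf 1-\delta$ lies in $t^n\Lambda$ with $n$ as large as we please. So $E(\delta\otimes f^v,s)$ is holomorphic. Now apply $\mathcal O\mathcal H$. ∎

By (4.3) and Lemma 4.2(ii), $e_K\delta=C^{-1}A_1\mathbf 1$ is a unit times $t^d\mathbf 1$. So $t^d\mathbf 1\in\Delta$. Every section is spherical at some adapted place. This proves Theorem 1(a) at integral points.

## 6. The upper bound in general

Suppose $(\chi,s_0)$ is not integral. Then $\chi$ has order at most $6$. If $\alpha_P$ is the simple coroot outside $M$, then $\alpha(\lambda^0)\equiv j(\alpha)\alpha_P(\lambda^0)\pmod{\mathbb Z}$.

Let $m$ be the order of the pair $(\chi,\ \alpha_P(\lambda^0)\bmod\mathbb Z)$ if this is at most $6$, and let $m=60$ otherwise. Then
$$\mathrm{ord}(\chi)\mid m\mid60,\qquad \Psi=\{\alpha:m\mid j(\alpha)\}.$$

Let $\eta$ be a Dirichlet character modulo $61$ of order $m$. We use three auxiliary characters:

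- $\eta$ over $\mathbb Q$;
- $\eta\chi_{-4}$ over $\mathbb Q$, if $m$ is even;
- $\eta\circ\mathrm{Norm}$ over $\mathbb Q(i)$.

Each has order $m$. So each is integral at $s_0$, with the same $\Psi$, $W_0$, $\mathcal R$, $\gamma$ and $d$ as $(F,\chi)$. Their adapted places define the lattice $\Lambda$.

The $L$-functions of their powers are products of Dirichlet $L$-functions of conductor dividing $244$. These have no zeros in $(0,1)$, by Platt's rigorous verification [P], which includes nonvanishing at $1/2$. So $\zeta=\mathbf 1$ for the auxiliary characters.

**Proposition 6.1.** *The lattice $\Lambda$ is a ring, and it contains $\Lambda_u$ for every place $u$ of $F$.*

*Proof.* Work with an auxiliary character and an adapted place $v$. Take a factorizable section $f^v$ and put $a=\prod_{u\ne v}a(f_u)$. By Proposition 5.2 and (3.3),
$$\sum_wr_w\gamma_wa_wb_w\in\mathcal O\qquad(b\in\Delta).$$
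By Lemma 4.2(i) and (ii), this says that $(b,a)/A_1\in\mathcal O$ for all $b\in\Delta$. For $h\in\mathcal H_0$ we obtain
$$(ha)_1=(\delta,ha)/A_1=(h^*\delta,a)/A_1\in\mathcal O.$$
So $a\in\Lambda$ by (4.2).

We now choose $f^v$ in three ways. At all unspecified finite places take $a(f_u)=\mathbf 1$, which Lemma 4.1 allows.

First use the even auxiliary character over $\mathbb Q$, the spherical vector at infinity, and arbitrary sections at two further adapted primes. This gives $\Lambda\cdot\Lambda\subset\Lambda$.

Next let $u$ be a finite place of $F$. By Dirichlet's theorem there is a good prime $p\ne v$ at which the even auxiliary character has the same order as $\chi_u$. An arbitrary section at $p$ gives $\Lambda_p\subset\Lambda$, and $\Lambda_u=\Lambda_p$ by Lemma 4.1.

Finally, every archimedean pair $(F_u,\chi_u)$ is the archimedean component of an auxiliary pair. Indeed, both signs are available when $m$ is even, and $\chi_u$ is trivial when $m$ is odd or $u$ is complex. An arbitrary section at infinity gives $\Lambda_u\subset\Lambda$. ∎

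**Lemma 6.2.** *The vector $\zeta$ attached to $(F,\chi)$ lies in $\Lambda$.*

*Proof.* Define the *type* of a coroot with $\alpha(\lambda^0)\notin\mathbb Z$ to be $(\chi^{j(\alpha)},\varrho_\alpha)$. The type is $W_0$-invariant and depends only on $j(\alpha)$. If $\alpha$ has type $k=(\xi,\varrho)$, then $-\alpha$ has type $\bar k=(\xi^{-1},1-\varrho)$.

Put $Z_x(z)=(z-x)/(z+1-x)$. Let $\phi^{k,\varepsilon}_\alpha$ be $Z_{\varrho+\varepsilon}$ on type $k$ and $Z_{1-\varrho-\varepsilon}$ on type $\bar k$. Take the product of the two if $k=\bar k$, and take $1$ on all other coroots.

The functional equation gives $o_\alpha=o_{-\alpha}$. This order is even when $k=\bar k$, because a character with trivial square has root number $1$. So $\zeta$ is a product of vectors $[\phi^{k,0}]$. Since $\Lambda$ is a ring, it suffices to treat one of them. For small $\varepsilon\ne0$, Lemma 3.1 gives $[\phi^{k,\varepsilon}]\in\mathcal R\subset\Lambda$.

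We claim that each coordinate $[\phi^{k,\varepsilon}]_w$ is holomorphic in $(s,\varepsilon)$ near $(s_0,0)$. The root spaces of $\mathrm{Inv}(w)$ in $\hat{\mathfrak n}_j$ span a subspace stable under the lowering operator of the principal $\mathfrak{sl}_2$. This is because $w\alpha<0$ and $w\beta>0$ imply $w(\alpha-\beta)<0$.

A homogeneous Jordan basis splits the corresponding values $\alpha(\lambda_s)$ into strings $z,z+1,\dots,js+n$. Each string ends at a lowest weight vector, so $n\ge0$. The product of $Z_x$ over a string is $(z-x)/(js+n+1-x)$. Its denominator is positive for $s>0$ and $x<1$, which proves the claim.

Membership of a vector of $\mathcal O^{W^M}$ in the full lattice $\Lambda$ is a linear condition on finitely many Taylor coefficients. So we may let $\varepsilon\to0$. ∎

**Proof of Theorem 1(a).** By Proposition 6.1 and Lemma 6.2, the vector $r\zeta\prod_ua(f_u)$ in (3.3) lies in $\Lambda$. So does its product with any element of $\mathcal R$. By Lemma 4.2(iii), $t^dE_B(f,s)$ is holomorphic on $T(\mathbb A)$ for every $f$. The Iwasawa decomposition finishes the proof. ∎

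*Remark.* The ring $\Lambda$ is finite over $\mathcal O$, so $\Lambda\subset\mathcal O^{W^M}$. The proof of Proposition 6.1 works with $m=60$ at every $s_0>0$. Hence, over $\mathbb R$ and for $\chi_u\in\{1,\mathrm{sgn}\}$, all the operators $N_u(w,\lambda_s)$ with $w\in W^M$ are holomorphic on $I_u(s)$ at every $s>0$.

## 7. The bound is attained

Assume $d>0$ and (NV), so that $\zeta=\mathbf 1$. Choose $y\in W$ with $y\lambda^0$ antidominant. For $w\in yW_0$, the set $\mathrm{Inv}(w)$ consists of all positive $\alpha$ with $\alpha(\lambda^0)>0$ and some with $\alpha(\lambda^0)=0$. So $yW_0\subset W^M$, and each $\ell_{u,w}$ is holomorphic at $\lambda^0$. By (3.2), its value there is independent of $w\in yW_0$.

This value is nonzero on $I_u(s_0)$. To see this, let $w_G$ and $w_M$ be the longest elements of the two Weyl groups. Put $\lambda^+=w_Gy\lambda^0$, which is dominant, and $w_1=w_My^{-1}w_G$. Then
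$$N_u(w_G,\lambda^+)=\pm N_u(y,\lambda^0)\,N_u(w_M,w_M\lambda^0)\,N_u(w_1,\lambda^+).$$
Each factor is holomorphic, since it inverts only coroots with nonnegative value. The left side is nonzero: it is a unitary operator followed by a nonzero multiple of a convergent intertwining integral. The middle factor on the right has image $I_u(s_0)$. So $N_u(y,\lambda^0)$ is nonzero on $I_u(s_0)$.

After translating by $K$, we can therefore choose $f$ such that $a=\prod_ua(f_u)$ satisfies $a_w(s_0)=1$ for all $w\in yW_0$.

Suppose that $t^{d-1}E(f,s)$ is holomorphic. The vectors $(w\theta_{\lambda_s})(\mathbf t)$, for $\mathbf t\in T(\mathbb A)$, span a $t$-adically dense subspace of $\mathcal R$, by linear independence of distinct characters and their derivatives. So (3.3) gives
$$t^{d-1}\sum_wr'_w\gamma_wa_w\in\mathcal O\qquad\text{for all }r'\in\mathcal R.$$
Take $r'_w=\prod_{\alpha\in\Phi_0^+}(y\alpha)(w\lambda_s)$ on $yW_0$, and $r'_w=0$ elsewhere. For $w=yx$ with $x\in W_0$,
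$$r'_w=\mathrm{sgn}(x)\,C_1t^{n_0},\qquad\gamma_w=\mathrm{sgn}(x)\,C_2t^{-n_1}(1+O(t)),$$
where $C_1,C_2$ are nonzero and independent of $x$. The second sign arises because each inverted coroot in $\Phi_0$ contributes $\gamma_\alpha(0)=-1$. The sum therefore has a pole of order exactly $n_1-n_0=d$. This contradiction proves (b).

For (c), it suffices to show that $d>0$ makes the values $\alpha(\lambda^0)$ on $\hat{\mathfrak n}_1$ integral. All values are then integral, and (NV) is empty. This is clear if $j=1$ contributes to $d$.

For a classical group with $\hat{\mathfrak n}_2\ne0$, one has $\hat{\mathfrak n}_1=S_a\otimes V$.

- If the dual is orthogonal, $V$ has odd-dimensional summands and $\hat{\mathfrak n}_2=\wedge^2S_a$. A contribution from $j=2$ forces $2s_0\equiv a-1\pmod2$.
- If the dual is symplectic, $V$ is irreducible of even dimension and $\hat{\mathfrak n}_2=\mathrm{Sym}^2S_a$. A contribution from $j=2$ forces $2s_0\equiv a\pmod 2$.

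In both cases the values on $\hat{\mathfrak n}_1$ are integral. For $G_2$, the sequences $(\hat{\mathfrak n}_j)$ are $(S_4,S_1)$ and $(S_2,S_1,S_2)$. There $d>0$ forces $s_0\in\frac12+\mathbb Z$, with the same conclusion. ∎

## 8. Proof of Theorem 3

Let $d$ now denote the bound in Theorem 3, and let $\varpi$ correspond to $|\det|$.

**Parameters.** By [A] and [MW2], a datum $(L,\pi',\mu')$ as in (F) has a formal parameter $\bigoplus_\eta\eta\otimes U_\eta$, where $\eta$ runs over cuspidal representations of general linear groups. Each $U_\eta$ carries an $\mathfrak{sl}_2$-triple with nilpotent $e'$ and neutral element $h'$, and a commuting action of $Z(\hat L)^\circ$. At almost every $v$, the Satake parameter is
$$\bigoplus_\eta c_v(\eta)\otimes q_v^{-(h'/2+\mu')}|_{U_\eta}.$$
The spaces $U_\eta$ and $U_{\eta^\vee}$ are in duality. For self-dual $\eta$, the form is symmetric if $\eta$ has the type of $\hat G$, and alternating otherwise.

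Let $U$, $e$, $h$ and $X_0=h/2+s_0\varpi$ be these objects for the given series. Let $H$ be the isometry group of the collection $(U_\eta)$, a product of general linear, orthogonal and symplectic groups. Let $H_0$ be the centralizer of $X_0$, and let $\mathfrak h_i$ be the $i$-eigenspace of $\mathrm{ad}\,X_0$.

Expand the polar coefficients by Lemma 2.1 and (F), and discard terms with a different Hecke eigensystem. By Jacquet–Shalika [JS], we may identify the spaces of each remaining datum with $U$ in such a way that $h'/2+\mu'=X_0$. Then $\mu'$ is real and $e'\in\mathfrak h_1$.

Use the norm $|X|^2=\sum_\eta\deg(\eta)\,\mathrm{tr}(X^2|U_\eta)$, which comes from the standard representation of $\hat G$. Since $|\mu'|<s_0|\varpi|$,
$$|h'/2|^2=|X_0|^2-|\mu'|^2>|h/2|^2.$$
On each $U_\eta$ one has $\mathrm{tr}\,h^2=\sum(b^3-b)/3$, summed over the Jordan block sizes $b$. This is monotone for the closure order. So $e'$ lies outside $Y=\overline{H_0e}\subset\mathfrak h_1$.

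**An invariant polynomial.** Let $z\in\mathbb C[\mathfrak h_0]^{H_0}$ be the equivariant fundamental class of $Y$ in $\mathfrak h_1$. The torus $Z(\hat L)^\circ$ fixes the point $e'\notin Y$, so $z$ vanishes on its Lie algebra. The torus generated by $\varpi$ fixes the smooth point $e\in Y$, so
$$z(t\varpi)=\det\big(t\varpi\mid\mathfrak h_1/[\mathfrak h_0,e]\big).$$
This quotient has a basis of lowest weight vectors, one for each summand $S_\ell\subset\mathfrak h$ of $\varpi$-weight $j$ with $js_0-\frac{\ell-1}2=1$. Such $j$ are positive. The weight $1$ part of $\mathfrak h$ is $\bigoplus_{\tau_i\simeq\tau}S_a\otimes S_{b_i}$, and the weight $2$ part is $Q$. Hence $z(t\varpi)=ct^d$ with $c\ne0$.

**Approximation by Hecke operators.** Let $U_{\eta,x}$ be the $x$-eigenspace of $X_0$ on $U_\eta$. The ring $\mathbb C[\mathfrak h_0]^{H_0}$ is generated by the power sums $p_{\eta,x,n}(X)=\mathrm{tr}(X^n|U_{\eta,x})$.

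Take $v$ outside a finite set of places containing all the ramification of our finitely many data. The trace of the $k$-th power of the Satake parameter defines a Hecke operator at $v$. Its eigenvalue at $X_0+X$ is
$$\sum_{\eta,x,n}\mathrm{tr}\big(c_v(\eta)^k\big)\,q_v^{-kx}\,\frac{(-k\log q_v)^n}{n!}\;p_{\eta,x,n}(X).$$

The coefficients here are linearly independent as functions of $(v,k)$. Given a relation, choose the least $x=x_0$ occurring in it and an $\eta_0$ occurring with $x_0$. Multiply by $\overline{\mathrm{tr}(c_v(\eta_0)^k)}\,q_v^{-ky}\log q_v$ and sum over $(v,k)$. We obtain a relation among the logarithmic derivatives of the partial $L$-functions $L(y+x,\eta\times\eta_0^\vee)$ and their higher derivatives. At $y=1-x_0$, only the terms with $(\eta,x)=(\eta_0,x_0)$ have poles [JS, Sh], and those poles have distinct orders. This is a contradiction.

It follows that some Hecke operator $\mathsf T$ has eigenvalue equal to $z(X)$ up to any prescribed order at $X=0$. If that order is large, $\mathsf T$ kills every Laurent coefficient in our expansion, since $z$ vanishes on each $\mathrm{Lie}\,Z(\hat L)^\circ$. So
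$$\mathsf TE(f,s)=\big(ct^d+O(t^{d+1})\big)E(f,s)$$
is holomorphic at $s_0$. ∎
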